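\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\len}{\operatorname{len}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ghx}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{A linear bound for the exceptional locus of the complement of a smooth plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C$ be any smooth plane curve of degree $d\geq4$. We show that the rational curves with at most two places on $C$ have total degree at most $16d+O(1)$, with explicit constants. By a theorem of Guo, Hou, and Xie, these curves make up the exceptional locus of $\PP^2\setminus C$. The order of growth is optimal, and the bound gives a procedure that determines the exceptional locus in every case. The same method shows that the rational and elliptic curves on any smooth surface of large degree $d$ in $\PP^3$ have total degree at most $16d^2$.
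\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface and $D$ a simple normal crossing divisor, possibly empty. The \emph{exceptional locus} $\Exc(X\setminus D)$ is the smallest closed subvariety of $X$ containing every entire curve in $X\setminus D$. The Green--Griffiths--Lang Conjecture says that it differs from $X$ when $K_X+D$ is big. Call an integral curve $R\not\subset D$ \emph{exceptional} if $2g-2+s\leq0$, where $g$ is the genus of its normalization and $s$ is the number of points of the normalization over $D$. Such a curve carries an entire curve, so it lies in the exceptional locus.

For a smooth plane curve $C$, Contreras, Cummings, Riedl, and Torres \cite[Theorem 1.1]{CCRT} give three conditions on $2$-jet differentials, each of which implies the conjecture for $\PP^2\setminus C$. They use the third to compute the exceptional locus in examples. The first two do not describe that locus, and some curves satisfy none of the three. The qualitative question has since been settled in a preprint of Guo, Hou, and Xie, which contains the following.

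\begin{ghx}[{\cite[Theorem 1.5]{GHX}}]
If $C\subset\PP^2$ is smooth of degree at least $4$, then $(\PP^2,C)$ has finitely many exceptional curves, and every entire curve in $\PP^2\setminus C$ lies in one of them.
\end{ghx}

It remains to ask how large the exceptional locus can be. We answer this up to a constant factor, in all degrees and with no condition on $C$ beyond smoothness.

\begin{thm}\label{main}
Let $C\subset\PP^2$ be a smooth curve of degree $d\geq4$. The sum of the degrees of all exceptional curves of $(\PP^2,C)$ is at most
\[
B(d)=\begin{cases}
\frac{95}{6}\,d+700 & \text{if } d\geq 60,\\
10^4 & \text{if } 9\leq d\leq 59,\\
10^{4000} & \text{if } 4\leq d\leq 8.
\end{cases}
\]
Consequently all entire curves in $\PP^2\setminus C$ lie in one plane curve of degree at most $B(d)$.
\end{thm}

Only the last sentence uses \cite{GHX}. The bound itself, including finiteness, is proved independently. The exceptional locus can have degree at least $3d$, and a single component can have degree $d-1$ (Section~\ref{sec:examples}). So linear growth is optimal. We do not determine the best slope, which lies between $3$ and $95/6$.

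The bound yields a test with no inconclusive case, although not a practical one.

\begin{cor}\label{algorithm}
There is an algorithm that computes $\Exc(\PP^2\setminus C)$ for every smooth curve $C$ of degree at least $4$ defined over $\overline{\mathbb Q}$.
\end{cor}

For $d\geq9$, Theorem~\ref{main} follows from a statement about general logarithmic surfaces. Write $K=K_X+D$, $c_2=c_2(\Omega_X(\log D))$, and $\rho=c_2/K^2$. Let $\xi$ be the tautological class on the bundle $X_1$ of lines in $T_X(-\log D)$.

\begin{thm}\label{general}
Suppose that $K$ is ample and $c_2\geq0$. Let $\ell\leq1$ and $b\leq2$ be positive rational numbers with $b\ell\leq\frac12$. Assume that $\xi+\ell K$ is nef and
\begin{equation}\label{star}
\ell^2(\rho+\ell)(1+2b)(3+2b)<1-\rho+3\ell+3\ell^2 .
\end{equation}
Then, summing over all exceptional curves,
\[
\sum_R K\cdot R\;\leq\;\frac{(\rho+\ell)(1+2b)}{\ell b^2}\,K^2 .
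\]
\end{thm}

\begin{cor}\label{P3}
On any smooth surface of degree $d\geq12$ in $\PP^3$, the curves of geometric genus at most one have total degree at most $2552\,d(d-4)$. For all sufficiently large $d$, their total degree is at most $16d^2$.
\end{cor}

For comparison, the Fermat surface contains $3d^2$ lines, and Segre's bound for lines alone is $(d-2)(11d-6)$ \cite{Segre}.

Bogomolov \cite{Bog} proved finiteness of rational and elliptic curves on surfaces of general type with $c_1^2>c_2$, and Miyaoka \cite{Miy} bounded their canonical degrees explicitly under the same hypothesis. That hypothesis fails for smooth plane curves of degree at least $4$ and for surfaces in $\PP^3$. Xie and Zhao \cite{XZ} bound the degrees of exceptional curves over a Zariski open set of parameters, using a web obtained from $2$-jet differentials and results of Lu and Miyaoka \cite{LM}. A bound of this kind for every $d\geq4$ is deduced in \cite{GHX} from work of OpenAI on Witt jets. These bounds serve to pass from very general to general members of a family. We know of no earlier bound of optimal order that holds for every member.

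Our proof of Theorem~\ref{general} uses only $1$-jets. For plane curves there are no negatively twisted $1$-jet differentials \cite[Theorem 3.2]{CCRT}, so we construct a positively twisted one by interpolation. Its zero divisor in $X_1$ has high multiplicity along the lifts of the exceptional curves. If there are too many of these curves, the contact form on this divisor violates Bogomolov--Sommese vanishing. Working on a web goes back to \cite{Bog}, the use of logarithmic forms along the curves to be bounded to \cite{LM,Miy}, and interpolation through tangent lifts appears in incidence geometry \cite{ESZ}.

For $4\leq d\leq8$ we use Witt jets. The idea of applying them to this problem is due to OpenAI. We know that work only through the accounts in \cite{GHX,GHX2}, and we claim no priority for the method. Our self-contained version combines $p$-jet spaces \cite{Buium}, the Riemann--Roch count of Green and Griffiths \cite{GG}, and the argument of Faltings' product theorem \cite{Fal}.

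Section~\ref{sec:contact} studies the contact form along tangent lifts. Section~\ref{sec:webs} proves Theorem~\ref{general}. Section~\ref{sec:numbers} deduces Theorem~\ref{main} for $d\geq9$ and Corollary~\ref{P3}. Section~\ref{sec:witt} treats $4\leq d\leq8$, and Section~\ref{sec:examples} gives the algorithm and the examples.

\section{Tangent Lifts and the Contact Form}\label{sec:contact}

Let $\pi:X_1\to X$ be the projection. We omit pullbacks of divisor classes from the notation. The tautological sequence
\[
0\to M\to\pi^*\Omega_X(\log D)\to\O(\xi)\to0
\]
gives $M=K-\xi$, $M\cdot\xi=c_2$, and $K_{X_1}+\pi^*D=2M$. Hence, for $Y\sim m\xi+L$ with $L$ a divisor on $X$,
\begin{equation}\label{products}
\begin{gathered}
M\cdot K\cdot Y=-K\cdot L,\qquad M^2\cdot Y=-mc_2-K\cdot L,\\
(\xi+\ell K)^3=(1-\rho+3\ell+3\ell^2)K^2 .
\end{gathered}
\end{equation}
The subbundle inclusion $M\subset\Omega_{X_1}(\log\pi^*D)$ is the \emph{contact form}.

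Let $V$ be a smooth projective threefold with a simple normal crossing divisor $\Delta$. Let $\Gamma\not\subset\Delta$ be an integral curve with normalization $\overline\Gamma$, and let $S\subset\overline\Gamma$ be the reduced preimage of $\Delta$. We write $N_\Gamma$ and $I_\Gamma$ for the kernel and image of
\[
\Omega_V(\log\Delta)|_{\overline\Gamma}\longrightarrow\Omega_{\overline\Gamma}(S).
\]
Thus $N_\Gamma$ is a subbundle of rank two, of degree $(K_V+\Delta)\cdot\Gamma-\deg I_\Gamma$. The displayed map is surjective at the points of $S$.

\begin{lemma}\label{lift}
Let $R$ be an exceptional curve, let $\Gamma\subset X_1$ be its tangent lift, and set $r=-\xi\cdot\Gamma$.
\begin{enumerate}
\item[(a)] We have $r\geq0$ and $\deg N_\Gamma\leq2K\cdot R+3r$. Moreover, $N_\Gamma$ is an extension of two line bundles of degree at most $K\cdot R+2r$.
\item[(b)] For a line bundle $G$ on $X_1$, the sections of multiplicity at least $j$ along $\Gamma$, modulo those of multiplicity at least $j+1$, inject into $H^0(\overline\Gamma,G\otimes\sym^jN_\Gamma)$.
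\end{enumerate}
\end{lemma}

\begin{proof}
By definition of the lift, $\O(\xi)|_{\overline\Gamma}$ is the image of $\Omega_X(\log D)|_{\overline\Gamma}$ in $\Omega_{\overline\Gamma}(S)$. Therefore $-r\leq\deg I_\Gamma\leq0$, and
\[
\deg N_\Gamma=2(K\cdot R+r)-\deg I_\Gamma\leq2K\cdot R+3r.
\]
Since $M|_{\overline\Gamma}$ is a subbundle of $N_\Gamma$ of degree $K\cdot R+r$, this proves (a).

A section of multiplicity at least $j$ along $\Gamma$ has multiplicity at least $j$ at every point of $\Gamma$. Its Taylor term of order $j$ thus defines a regular section of $G\otimes\sym^j\Omega_{X_1}(\log\pi^*D)$ on $\overline\Gamma$. This section lies in the subbundle $G\otimes\sym^jN_\Gamma$ generically, hence everywhere. It is zero exactly when the multiplicity exceeds $j$.
\end{proof}

The next result measures the vanishing of a form along curves that annihilate it. The curves may have arbitrary singularities and intersections.

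\begin{prop}\label{blowup}
Let $\omega:M\to\Omega_V(\log\Delta)$ be a map from a line bundle. Let $\Gamma_1,\dots,\Gamma_k\not\subset\Delta$ be distinct integral curves on which $\omega$ pulls back to zero. Let $Y\not\subset\Delta$ be a prime divisor, and put $\mu_i=\mult_{\Gamma_i}Y$. Then there are a resolution $\widetilde Y\to Y$, a simple normal crossing divisor $\widetilde\Delta$ on $\widetilde Y$, and an effective divisor $E$ on $\widetilde Y$ such that
\begin{enumerate}
\item[(a)] the pullback of $\omega$ extends to a map $M(E)\to\Omega_{\widetilde Y}(\log\widetilde\Delta)$;
\item[(b)] $E\cdot G=\sum\mu_i\,G\cdot\Gamma_i$ for every divisor $G$ on $V$;
\item[(c)] $E^2\geq-\sum(Y\cdot\Gamma_i+\mu_i\deg N_{\Gamma_i})$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a point of $\Gamma=\bigcup\Gamma_i$ \emph{good} if $\Gamma$ is smooth there and has local intersection number at most one with $\Delta$.

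Suppose first that every point is good. Then $N_{\Gamma_i}$ is the usual conormal bundle. Locally $\Gamma=\{y=z=0\}$, and $\Delta$ is $\{x=0\}$ or empty. The coefficient of $dx/x$, respectively $dx$, in $\omega$ lies in $(y,z)$. Blow up $\Gamma$, with exceptional divisor $\mathcal E=\sum\mathcal E_i$. As logarithmic forms, $dy$ and $dz$ vanish along $\mathcal E$, and so does $\omega$. The strict transform of $Y$ has class $Y-\sum\mu_i\mathcal E_i$, and
\[
G\cdot\mathcal E_i^2=-G\cdot\Gamma_i,\qquad \mathcal E_i^3=\deg N_{\Gamma_i}.
\]
So the pullback of $\mathcal E$ to a log resolution of the strict transform satisfies (a), (b), and (c), the last with equality.

We reduce to this case by two kinds of blowup $V'\to V$. In each, $F$ is the exceptional divisor, $\Delta'$ is the union of $F$ with the preimage of $\Delta$, and $Y'$, $\Gamma_i'$ are strict transforms.

\emph{Type 1: blow up a double curve of $\Delta$.} The logarithmic cotangent bundle pulls back, so the $N_{\Gamma_i}$ are unchanged. Also $Y'\cdot\Gamma_i'\leq Y\cdot\Gamma_i$. Hence the result on $V'$ implies the result on $V$.

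\emph{Type 2: blow up a point $q\in\Gamma$ lying on at most one component of $\Delta$.} If $q\in\Delta=\{x=0\}$, taking the residue of $\omega$ on a branch of $\Gamma$ shows that the coefficient of $dx/x$ vanishes at $q$. So, whether or not $q\in\Delta$, the form extends to $M(F)\to\Omega_{V'}(\log\Delta')$. Put $e_i=\mult_q\Gamma_i$ and $\nu=\mult_qY$. Then
\[
Y'\cdot\Gamma_i'=Y\cdot\Gamma_i-\nu e_i,\qquad F^2\cdot Y'=-\nu,\qquad \deg N_{\Gamma_i'}=\deg N_{\Gamma_i}+2e_i .
\]
To check the last formula, note that if $q\in\Delta$, the log canonical class gains $2F$ and $I_{\Gamma_i}$ is unchanged. If $q\notin\Delta$, it gains $3F$, while on a branch of multiplicity $e$ the generator $t^{e-1}dt$ of $I_{\Gamma_i}$ becomes $dt/t$.

Suppose $E'$ satisfies the proposition for $M(F)$ on $V'$. Then $E=E'+F|_{\widetilde Y}$ satisfies (a) and (b) on $V$. Since $E'\cdot F=\sum\mu_ie_i$,
\[
E^2=E'^2+2\sum\mu_ie_i-\nu\geq-\sum(Y\cdot\Gamma_i+\mu_i\deg N_{\Gamma_i})+\nu\Big(\sum e_i-1\Big),
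\]
which gives (c).

Now apply Type 1 whenever $\Gamma$ meets a double curve of $\Delta$, and otherwise apply Type 2 at a bad point. Only the finitely many branches through the original bad points are ever affected. The intersection number of a branch with the boundary can increase only once, when the branch first meets the boundary. It drops whenever the branch meets a center of Type 1. So Type 1 occurs finitely often. Type 2 occurs finitely often at singular points of $\Gamma$, since point blowups resolve a curve. At a smooth point tangent to $\Delta$, it moves the branch onto a double curve and forces a step of Type 1. The process therefore ends with every point good.
\end{proof}

\section{Webs Through Exceptional Curves}\label{sec:webs}

In this section $K$ is ample, $c_2\geq0$, and $\xi+K$ is nef. Fix a finite sum $\Sigma=\sum R_i$ of distinct exceptional curves, with lifts $\Gamma_i$, and put $r_i=-\xi\cdot\Gamma_i$. Then $0\leq r_i\leq K\cdot R_i$.

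We use the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} in the following form. If $\Delta$ is a simple normal crossing divisor on a smooth complex projective surface, then a line bundle with a nonzero map to $\Omega^1(\log\Delta)$ is not big.

\begin{prop}\label{key}
Let $Y\sim m\xi+L$ be an effective divisor on $X_1$. Put $\mu_i=\mult_{\Gamma_i}Y$ and $u=\sum\mu_i\,K\cdot R_i$. Then for $0\leq t\leq\frac25$,
\[
2t(1-t)\,u-t^2\,L\cdot\Sigma\;\leq\;mc_2+K\cdot L .
\]
\end{prop}

\begin{proof}
Both sides are additive in $Y$, so we may assume that $Y$ is prime.

Suppose $Y$ is the preimage of a curve $L\subset X$. If $L\not\subset\Sigma$, the left side is nonpositive and the right side is positive. If $L=R_i$, the right side equals $u\geq1$. Adjunction gives $L\cdot\Sigma\geq R_i^2\geq-u-2\geq-3u$, so the left side is at most $(2t+t^2)u\leq u$.

Suppose now that $Y$ dominates $X$. Intersecting $Y$ with the fiber over a general point of $R_i$ shows that $\mu_i\leq m$. Set
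\[
v=L\cdot\Sigma+2u,\qquad w=mc_2+K\cdot L,\qquad q(s)=2su-s^2v .
\]
We must show that $q(t)\leq w$.

By Lemma~\ref{lift}(b), the bundle $\O(Y)\otimes\sym^{\mu_i}N_{\Gamma_i}$ has a nonzero section. Part (a) then gives
\[
0\leq L\cdot R_i-mr_i+\mu_i(K\cdot R_i+2r_i)\leq L\cdot R_i+2\mu_i\,K\cdot R_i .
\]
Summing over $i$, we get $v\geq0$.

Apply Proposition~\ref{blowup} to the contact form. Its pullback to $\widetilde Y$ is nonzero because $\widetilde Y\to X$ is generically \'etale. Hence $M+E$ is not big, and neither is $M+sE$ for $0\leq s\leq1$. For such $s$, formula \eqref{products} and Lemma~\ref{lift}(a) give
\begin{align*}
(M+sE)\cdot K&=su-K\cdot L,\\
(M+sE)^2&\geq-w+q(s)+\sum_i r_i\big(2s\mu_i-s^2(3\mu_i-m)\big)\geq q(s)-w .
\end{align*}
The last inequality uses $\mu_i\leq m$ and $s\leq1$.

Assume that $q(t)>w$. Take $s=u/v$ if $u<v$, and $s=1$ otherwise. This maximizes $q$ on $[0,1]$, so $(M+sE)^2>0$. In the first case $su=q(s)\geq q(t)$, and in the second $su\geq2tu\geq q(t)$. Thus $(M+sE)\cdot K>w-K\cdot L\geq0$. A class with positive square and positive degree against a nef class is big, which is a contradiction.
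\end{proof}

We next produce a divisor to which this inequality can be applied. Write $\sigma=K\cdot\Sigma/K^2$.

\begin{prop}\label{interpolation}
Let $\ell,b$ be positive rational numbers such that $b\ell\leq\frac12$, the class $\xi+\ell K$ is nef, and
\[
\sigma\ell^3b^2(3+2b)<1-\rho+3\ell+3\ell^2 .
\]
For $m$ large and divisible, some member of $|m(\xi+\ell K)|$ has multiplicity at least $mb\ell$ along every $\Gamma_i$.
\end{prop}

\begin{proof}
Let $G=\O(m(\xi+\ell K))$. By nefness and \eqref{products},
\[
h^0(G)=\tfrac{m^3}{6}(1-\rho+3\ell+3\ell^2)K^2+O(m^2).
\]
For $j\leq m/2$, the bundle $G\otimes\sym^jN_{\Gamma_i}$ is filtered by $j+1$ line bundles of degree at most
\[
m(\ell K\cdot R_i-r_i)+j(K\cdot R_i+2r_i)\leq(m\ell+j)K\cdot R_i .
\]
By Lemma~\ref{lift}(b), the required multiplicities impose at most
\[
\sum_i\sum_{j<mb\ell}(j+1)\big((m\ell+j)K\cdot R_i+1\big)=\tfrac{m^3}{6}\,\sigma\ell^3b^2(3+2b)K^2+O(m^2)
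\]
linear conditions. This is less than $h^0(G)$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Since $\ell\leq1$, the class $\xi+K$ is nef. Suppose that some finite sum $\Sigma$ violates the bound. The function $x^2/(1+2x)$ is increasing for $x>0$, so there is $b_0\in(0,b)$ with
\[
\sigma\ell b_0^2=(\rho+\ell)(1+2b_0).
\]
By \eqref{star}, we have $\sigma\ell^3b_0^2(3+2b_0)<1-\rho+3\ell+3\ell^2$. Choose a rational $b_1\in(b_0,b)$ for which this inequality still holds.

Proposition~\ref{interpolation} gives a divisor $Y\sim m(\xi+\ell K)$ with $u\geq mb_1\ell\,K\cdot\Sigma$. Apply Proposition~\ref{key} with $t=b_1/(1+2b_1)\leq\frac25$ and divide by $mK^2$. The result is
\[
\frac{\sigma\ell b_1^2}{1+2b_1}\leq\rho+\ell,
\]
which contradicts $b_1>b_0$.
\end{proof}

\section{Explicit Bounds in Degree at Least Nine}\label{sec:numbers}

Condition \eqref{star} persists when $\rho$ decreases. We will use the following choices.

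\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}cccccc@{}}
\toprule
$\rho$ & $\ell$ & $b$ & Left side of \eqref{star} & Right side of \eqref{star} & Bound for $\sigma$\\
\midrule
$8/5$ & $1/3$ & $1/20$ & $9889/13500$ & $9900/13500$ & $2552$\\
$19/12$ & $1/3$ & $1/16$ & $575/768$ & $576/768$ & $1656$\\
$3/2$ & $1/3$ & $1/8$ & $715/864$ & $720/864$ & $440$\\
$61/48$ & $1/4$ & $2/5$ & $12483/19200$ & $12800/19200$ & $69$\\
\bottomrule
\end{tabular}
\end{center}

Let $C=\{f=0\}$ be a smooth plane curve of degree $d$. As in \cite[Section 3]{CCRT}, there is an exact sequence
\begin{equation}\label{euler}
0\to\O(-d)\xrightarrow{\ \nabla f\ }\O(-1)^3\to\Omega_{\PP^2}(\log C)\to0 .
\end{equation}
Put $\kappa=d-3$. Then $K^2=\kappa^2$ and $c_2=d^2-3d+3$, so $\rho=1+3/\kappa+3/\kappa^2$. The class $\xi+\ell K$ is nef for $\ell\geq1/\kappa$, and $\deg\Sigma=\sigma\kappa$.

\begin{proof}[Proof of Theorem~\ref{main} for $d\geq9$]
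The last three rows of the table apply for $d\geq9$, $d\geq10$, and $d\geq15$, respectively. They bound $\deg\Sigma$ by $9936$ for $d=9$, by $4840$ for $10\leq d\leq14$, and by $3864$ for $15\leq d\leq59$.

For $d\geq60$, take $b=2$ and $\ell=\frac3{35}-\frac2\kappa>\frac1{20}$. The right side of \eqref{star} equals $3(\ell-\frac1\kappa)(1+\ell+\frac1\kappa)$, and $\rho\leq1+\frac4\kappa$. So \eqref{star} follows from
\[
\frac{35\ell}{3}=1-\frac{70}{3\kappa}<\Big(1-\frac{20}\kappa\Big)\Big(1-\frac3\kappa\Big)\leq\Big(1-\frac1{\kappa\ell}\Big)\frac{1+\ell+1/\kappa}{\rho+\ell}.
\]
Theorem~\ref{general} now gives
\[
\deg\Sigma\leq\frac54\kappa\Big(1+\frac\rho\ell\Big)\leq\frac54\kappa+\frac{175}{12}\cdot\frac{\kappa(\kappa+4)}{\kappa-24}\leq\frac54\kappa+\frac{175}{12}(\kappa+49)<\frac{95}6d+700.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{P3}]
Take $D=0$ and $\kappa=d-4$. Then $\rho=1+4/\kappa+6/\kappa^2$ and $\deg\Sigma=\sigma d\kappa$. Since $\Omega_X(2)$ is globally generated, $\xi+\ell K$ is nef for $\ell\geq2/\kappa$. The first row of the table applies for $d\geq12$.

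For $b=2$ and fixed $\ell<\frac3{35}$, the hypotheses of Theorem~\ref{general} hold once $d$ is large. The bound for $\sigma$ tends to $\frac54(1+\frac1\ell)$, which is less than $16$ when $\ell$ is close to $\frac3{35}$.
\end{proof}

\section{Witt Jet Differentials and Curves of Low Degree}\label{sec:witt}

Let $k=\overline{\mathbb F}_p$ and $W=W(k)$. For a $k$-algebra $A$, let $W_{n+1}(A)$ be the ring of Witt vectors $(w_0,\dots,w_n)$. We write $[a]$ for the Teichm\"uller lift and $\mathsf V$ for the shift. We use the standard identities
\[
\mathbf w=\sum\mathsf V^j[w_j],\qquad [a]\mathbf w=(a^{p^j}w_j)_j,\qquad \mathsf V^i[a]\cdot\mathsf V^j[b]=\mathsf V^{i+j}[a^{p^j}b^{p^i}].
\]
We also use that addition is \emph{isobaric}: if $i$th components are given degree $p^i$, then the $j$th component of a sum is homogeneous of degree $p^j$.

Suppose $A=\bigcup A_m$ is a filtered $k$-algebra. Call $\mathbf w$ \emph{admissible} if $w_j\in A_{jp^j}$ for all $j$. The facts above show that admissible vectors form a $W$-subalgebra. It maps onto $A_0$ with nilpotent kernel.

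\subsection{The Sheaves of Witt Jet Differentials}
Let $X$ be smooth over $W$. Its \emph{jet space} is the $k$-scheme representing $A\mapsto X(W_{n+1}(A))$. A function $g$ on $X$ gives a Witt vector $\mathbf g=(g_0,\dots,g_n)$ of functions on the jet space, where $g_0$ is the reduction of $g$. Given \'etale coordinates, the lifting property of \'etale maps identifies the jet space with the affine space over $X_k$ whose coordinates are their components of index $1,\dots,n$.

Let $D\subset X$ be a divisor that is smooth over $W$. Give weight $jp^j$ to the functions $g_j$ for $g$ regular, and to $g_j/g_0^{p^j}$ for $g$ regular and invertible off $D$. Let $\A_m$ be the $\O_{X_k}$-module spanned by their products of total weight at most $m$. These sheaves pull back under morphisms of pairs.

\begin{lemma}\label{graded}
The sheaf $\A_m$ is locally free. It has a filtration with quotients
\[
\bigotimes_{j=1}^n\sym^{a_j}\big((\mathrm{Fr}^{j})^*\Omega_{X_k}(\log D_k)\big),\qquad\sum jp^ja_j\leq m,
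\]
where $\mathrm{Fr}$ is the absolute Frobenius.
\end{lemma}

\begin{proof}
Choose \'etale coordinates adapted to $D$. For each coordinate $z$ and each $j\geq1$, take the variable $z_j/z_0^{p^j}$ if $z$ defines $D$, and $z_j$ otherwise. Filter the polynomial ring over $\O_{X_k}$ in these variables by weight. The Witt vectors of the coordinates are admissible. By unique lifting along \'etale maps, every $\mathbf g$ is admissible. If $g$ is a unit times a power of the equation of $D$, then $[g_0]^{-1}\mathbf g$ is a product of admissible vectors. Hence the monomials of weight at most $m$ form a basis of $\A_m$.

For $j\geq1$, the last component of $W_{j+1}$ is a square-zero ideal on which $\mathbf w$ acts by $w_0^{p^j}$. Taylor's formula therefore gives
\[
g_j=\sum_z(\partial g/\partial z)^{p^j}z_j+(\text{terms in variables of index less than }j).
\]
Order monomials lexicographically by their degrees $(a_n,\dots,a_1)$ in the variables of each index. The formula shows that this filtration is independent of coordinates and has the stated quotients.
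\end{proof}

From now on $X=\PP^2_W$, the divisor $D=C=\{f=0\}$ has degree $d\geq4$, and $p>d$. Fix $n=400$. For a positive integer $N$, put $m=(2n+1)N$ and $q=(d-3)N$.

\begin{prop}\label{existence}
For $N$ sufficiently large, $H^0(\PP^2_k,\A_m(-q))\neq0$.
\end{prop}

\begin{proof}
The sequence \eqref{euler} holds over $k$. Off the finite set where two chosen partials of $f$ vanish, it exhibits $\Omega(\log C)$ as an extension of $\O(d-2)$ by $\O(-1)$. There $\A_m(-q)$ is filtered by line bundles $\O(\delta)$, with
\[
\delta=(d-2)\beta-\alpha-q,\qquad\alpha=\sum p^j\alpha_j,\qquad\beta=\sum p^j\beta_j .
\]
The index set consists of tuples of nonnegative integers with $\sum_{j=1}^njp^j(\alpha_j+\beta_j)\leq m$. Write $\langle\,\cdot\,\rangle$ for the average over this set.

By Serre duality, $h^2\leq\frac12\sum_{\delta<0}\delta^2$. Since $c_2$ exceeds $(-1)(d-2)$ by $(d-1)^2$, the splitting principle and the symmetry between $\alpha$ and $\beta$ give
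\[
\operatorname{ch}_2\A_m(-q)=\tfrac12\sum\big(\delta^2-(d-1)^2(\alpha-\beta)^2\big).
\]
Riemann--Roch then yields
\[
\frac{2h^0(\A_m(-q))}{\operatorname{rank}\A_m}\geq\langle\max(\delta,0)^2\rangle-(d-1)^2\langle(\alpha-\beta)^2\rangle-O(N).
\]

As $N\to\infty$, the points $(jp^j\alpha_j/m,\,jp^j\beta_j/m)_j$ equidistribute in the simplex $\{t_i\geq0,\ \sum t_i\leq1\}\subset\mathbb R^{2n}$. On this simplex each $t_i$ has mean $1/(2n+1)$. If $\sum c_i=0$, then $(\sum c_it_i)^2$ has mean $\sum c_i^2/((2n+1)(2n+2))$. Using $\sum_{j\leq400}1/j>6.5$ and $\sum1/j^2=\pi^2/6$, we obtain for large $N$
\[
\langle\delta\rangle\geq5.5\,(d-3)N,\qquad\langle(\alpha-\beta)^2\rangle\leq\tfrac{\pi^2}3N^2 .
\]
Finally, $\langle\max(\delta,0)^2\rangle\geq\langle\delta\rangle^2$, $d-1\leq3(d-3)$, and $5.5^2>3\pi^2$. So $h^0>0$ for large $N$.
\end{proof}

Fix affine coordinates $x,y$, with line at infinity $L_\infty$, and identify $\O(-q)$ with $\O(-qL_\infty)$. A section $P$ of $\A_m(-q)$ is then a rational function of $(\mathbf x,\mathbf y)$. Using Witt addition, expand
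\begin{equation}\label{taylor}
P(\mathbf x,\mathbf y+\mathbf h)=\sum_aP_a(\mathbf x,\mathbf y)\,h_0^{a_0}\cdots h_n^{a_n},\qquad\text{and put}\quad|a|=\sum p^ja_j .
\end{equation}

\begin{lemma}\label{derivative}
Each $P_a$ is a global section of $\A_m(|a|C-qL_\infty)$.
\end{lemma}

\begin{proof}
Work near a point of $\PP^2_k$, and let $z$ be a local equation of $C$ (a unit if the point is off $C$). Consider the filtered ring with pieces
\[
\B_i=\A_i[[h_0/z_0,\ h_1/z_0^p,\ \dots,\ h_n/z_0^{p^n}]].
\]
The translation $y\mapsto y+h$ extends to an action on $\PP^2_W$. It sends a regular function $g$ to $g+hg'$, where $g'$ is regular near $h=0$. Lemma~\ref{graded}, applied to $\PP^2\times\mathbb A^1$, shows that the Witt vectors of $g'$ and $g+hg'$ are admissible over $\B$. The vector $[z_0]^{-1}\mathbf z$ is sent to
\[
[1+z_0'h_0/z_0]^{-1}\big([z_0]^{-1}\mathbf z+\mathbf z'\cdot[z_0]^{-1}\mathbf h\big).
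\]
This is admissible too, because the components of $[z_0]^{-1}\mathbf h$ lie in $\B_0$. Thus translation sends $\A_m$ into $\B_m$. It also preserves the ideal of $L_\infty$, and the lemma follows.
\end{proof}

\subsection{A Zero Estimate}
Give $y_j$ degree $p^j$ for $0\leq j\leq n$. For $Q\in k[y_0,\dots,y_n]$, define $Q_a$ as in \eqref{taylor}. The \emph{index} of $Q$ at $\mathbf w\in W_{n+1}(k)$ is the least $|a|$ with $Q_a(\mathbf w)\neq0$. It is additive on products.

\begin{prop}\label{zero}
Let $0<\epsilon<1$, put $\Lambda=(n+1)!\,\epsilon^{-n-1}$, and assume $p>\Lambda$. Suppose that $Q\neq0$ has weighted degree at most $\Theta$. If $Q$ has index greater than $(n+1)\epsilon\Theta$ at $e$ points with distinct coordinates $y_0$, then $e\leq(n+1)^2\Lambda$.
\end{prop}

\begin{proof}
Let $I_i$ be the ideal generated by the $Q_a$ with $|a|\leq i\epsilon\Theta$, and let $Z_i$ be its zero set. Addition is isobaric and associative. Hence each $Q_a$ has weighted degree at most $\Theta$, and $(Q_a)_b$ is a linear combination of the $Q_c$ with $|c|=|a|+|b|$. It follows that elements of $I_i$ have index greater than $\epsilon\Theta$ at every point of $Z_{i+1}$.

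Each of the $e$ points lies in $Z_{n+1}\subset\dots\subset Z_0$, and $\dim Z_0\leq n$. So each lies on a common irreducible component $Z$ of $Z_i$ and $Z_{i+1}$ for some $i\leq n$. Let $r\geq1$ be the codimension of $Z$, and let $\len Z$ be the length of $\O/I_i$ at its generic point. For a subset $T\subset\{0,\dots,n\}$ of size $r$, put $\Pi(T)=\prod_{j\in T}\Theta/p^j$.

\emph{An upper bound.} Summing over the components of $Z_i$ on which $(y_j)_{j\notin T}$ is a transcendence basis, we have
\begin{equation}\label{bezout}
\sum\len Z\leq\Pi(T).
\end{equation}
Indeed, over the field $k(y_j:j\notin T)$ these components become isolated points of the scheme defined by $I_i$ in $\mathbb A^r$. The substitution $y_j=v_j^{p^j}$ for $j\in T$ is finite flat of degree $\prod_{j\in T}p^j$, and it gives equations of ordinary degree at most $\Theta$. So \eqref{bezout} is B\'ezout's inequality.

\emph{A lower bound.} The forms
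\[
\omega_j=\sum_{l\leq j}y_l^{p^{j-l}-1}\,dy_l
\]
are invariant under Witt translation, since $\omega_j$ is the reduction of $p^{-j}$ times the differential of the $j$th ghost component. At the origin $\omega_j=dy_j$. We claim that if $(\omega_j)_{j\notin T}$ is a basis of $\Omega_{k(Z)/k}$, then
\begin{equation}\label{multiplicity}
\len Z\geq\frac{\epsilon^r}{r!}\,\Pi(T)\geq\frac{\Pi(T)}\Lambda .
\end{equation}
At a general point $\mathbf w\in Z$, the ring $\O/I_i$ is Cohen--Macaulay and the slice $\{\mathbf w+\mathbf h:h_j=0\text{ for }j\notin T\}$ is transverse to $Z$. So $\len Z$ is the colength of $I_i$ on the slice at $\mathbf w$. There $I_i$ lies in the ideal generated by the monomials $h^a$ with $|a|>\epsilon\Theta$. The number of remaining monomials is at least the volume of the simplex $|a|\leq\epsilon\Theta$, which proves the claim.

\emph{Comparison.} Let $T$ be the set of $j$ for which $\omega_j$ depends linearly on $\omega_0,\dots,\omega_{j-1}$ in $\Omega_{k(Z)/k}$. By triangularity, both $(\omega_j)_{j\notin T}$ and $(dy_j)_{j\notin T}$ are bases. In particular $|T|=r$, and $(y_j)_{j\notin T}$ is a transcendence basis.

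Suppose $\omega_j|_Z\neq0$ for some $j\in T$. Then $\omega_j$ can replace a basis element $\omega_l$ with $l<j$. This gives a set $T'$ satisfying \eqref{multiplicity} with $\Pi(T')\geq p\,\Pi(T)$. Since $p>\Lambda$, this contradicts \eqref{bezout}. So $\omega_j|_Z=0$ exactly when $j\in T$. The Cartier operator sends $\omega_j$ to $\omega_{j-1}$ for $j\geq1$, and therefore $T=\{0,\dots,r-1\}$.

Suppose $y_0$ is nonconstant on $Z$. Then it can replace some $y_l$ with $l\geq r$ in the transcendence basis. Now \eqref{bezout} gives $\len Z\leq\Pi(T)/p$, contradicting \eqref{multiplicity}. Thus $y_0$ is constant on $Z$, and our $e$ points lie on distinct components. For each of the $(n+1)^2$ pairs $(i,r)$, the bounds \eqref{bezout} and \eqref{multiplicity} with $T=\{0,\dots,r-1\}$ allow at most $\Lambda$ such components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $4\leq d\leq8$]
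Let $\Sigma=\sum R_i$ be a finite sum of distinct exceptional curves, of total degree $e$. Every plane curve meets $C$, so each $R_i$ has a normalization $\nu_i:\PP^1\to R_i$ for which $f\circ\nu_i$ is a monomial. Choose general affine coordinates $x,y$.

These data are defined over a finitely generated subring of $\C$, which we may take to be smooth over $\mathbb Z$. For every large prime $p$ we can therefore specialize them to $W$ so that:
\begin{itemize}
\item $C$ is smooth over $W$;
\item each $\nu_i$ is a morphism of pairs $(\PP^1_W,0+\infty)\to(\PP^2_W,C)$ of the same degree as before;
\item over $k$, a general line $x=\text{constant}$ meets $\Sigma$ transversally in $e$ distinct points of $\mathbb A^2$.
\end{itemize}
Take $\epsilon=10^{-7}$ and $p>\Lambda$. Then choose $N$ and $P\neq0$ as in Proposition~\ref{existence}.

The logarithmic cotangent bundle of $(\PP^1,0+\infty)$ is trivial. By Lemma~\ref{graded}, negative twists of its sheaf $\A_m$ have no sections. Lemma~\ref{derivative} therefore gives
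\begin{equation}\label{vanishing}
\nu_i^*P_a=0\qquad\text{whenever }d|a|<q .
\end{equation}

The function $Q=f(x_0,y_0,1)^mP$ is a polynomial in the $x_j$ and $y_j$. Its weighted degree is at most $\Theta=dm$, where $x_j$ and $y_j$ have degree $p^j$. To see this, consider the curve $s\mapsto([s]\mathbf x,[s]\mathbf y)$ for general $(\mathbf x,\mathbf y)$. The coordinates $1/y$ and $x/y$ show that it extends to $s=\infty$ in the jet space of $\PP^2\setminus C$, where $P$ is regular. So $Q$ has degree at most $dm$ in $s$.

Choose $\mathbf c\in W$ with general components $c_0,\dots,c_n$, so that $Q(\mathbf c,\cdot)\neq0$. By Hensel's lemma, the $e$ points of $\Sigma_k\cap\{x=c_0\}$ lift to points $(\mathbf c,\mathbf w)=\nu_i(t)$ with $t\in W^\times$. Their coordinates $w_0$ are distinct. By \eqref{vanishing}, the index of $Q(\mathbf c,\cdot)$ at each $\mathbf w$ is at least
\[
\frac qd=\frac{d-3}{801\,d^2}\,\Theta\geq\frac{\Theta}{16\cdot801}>401\,\epsilon\,\Theta .
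\]
Proposition~\ref{zero} gives $e\leq401^2\cdot401!\cdot10^{2807}<10^{4000}$.
\end{proof}

\section{The Algorithm and Examples}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{algorithm}]
For $1\leq e\leq B(d)$ and $0\leq j\leq de$, consider the triples $\nu$ of binary forms of degree $e$, without a common zero, that satisfy $f(\nu(s,t))=s^jt^{de-j}$. They form an explicit quasi-projective variety. The image of each such $\nu$ is an exceptional curve, and by Theorem~\ref{main} every exceptional curve arises in this way. Elimination computes the union of these images. By \cite[Theorem 1.5]{GHX}, this union is $\Exc(\PP^2\setminus C)$.
\end{proof}

The first two families below are among the inconclusive cases of \cite{CCRT}.

\begin{example}
Let $f=x^d+y^d+z^d$. Each of the $3d$ lines of $(x^d+y^d)(y^d+z^d)(z^d+x^d)=0$ meets $C$ in one point. So $B(d)$ cannot be replaced by anything smaller than $3d$.
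\end{example}

\begin{example}
Let $f=x^{d-1}y+y^{d-1}z+z^{d-1}x$. Then $f$ restricts to a monomial on the line $y=0$ and on the curve $[s^{d-2}t:s^{d-1}:-t^{d-1}]$. Permuting the variables cyclically gives three exceptional lines and three exceptional curves of degree $d-1$. Their total degree is again $3d$. In particular, even a bound for a single component must grow linearly.
\end{example}

\begin{example}
A general quartic has $28$ bitangents and $24$ flex lines, all exceptional. So the bound $3d$ fails for $d=4$.
\end{example}

These examples suggest asking whether $\deg\Exc(\PP^2\setminus C)\leq3d$ for all sufficiently large $d$. We have neither proved nor disproved this.

\end{document}
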